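\documentclass[11pt,reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nr}[1]{\lVert #1\rVert}
\newtheorem*{theoremA}{Theorem \ref{th:main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Near-Optimal Bounds for $k$-Sets with a Polynomial Margin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is conjectured that $n$ points of $\R^d$ have $O(n^{d-1+\eps})$ $k$-sets. We prove this bound, in every dimension, for the $k$-sets of a subset of the unit ball that can be cut off with a margin $n^{-C}$, where $C$ is any constant. In particular, the conjecture holds for all point sets whose coordinates are integers with $O(\log n)$ bits. As a consequence, we determine up to a factor $n^\eps$ the worst-case number of sites needed to approximate the $k$-distance to an arbitrary point set within $n^{-C}$, for $C$ large. We do not settle the conjecture for arbitrary real coordinates.
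\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points in $\R^d$. The \emph{$k$-distance} $\dd_{P,k}(x)$ is the quadratic mean of the distances from $x$ to its $k$ nearest neighbors in $P$. It serves in geometric inference as a distance to $P$ that tolerates outliers \cite{CCM}. It belongs to the class of functions
\[
\varphi_Q^w(x)=\Big(\min_{q\in Q}\nr{x-q}^2+w_q\Big)^{1/2},\qquad w_q\geq0,
\]
whose sublevel sets are unions of $|Q|$ balls. The cost of working with these sublevel sets is governed by the number of \emph{sites} $q\in Q$.

\paragraph{Complexity of the $k$-distance}
Following M\'erigot \cite{Mer}, let $\cN(\varphi,\eta)$ be the least number of sites of a function $\varphi_Q^w$ within uniform distance $\eta$ of $\varphi$. The number $\cN(\dd_{P,k},0)$ counts the cells of the order-$k$ Voronoi diagram of $P$. These cells correspond to $k$-sets of the lift of $P$ to a paraboloid, where a \emph{$k$-set} is a subset of $k$ points strictly separated from the others by a hyperplane. For small $\eta$, the complexity of the $k$-distance is therefore an instance of the $k$-set problem. The conjectured bound in that problem is $O(n^{d-1+\eps})$ for every $\eps>0$; the planar case goes back to Erd\H{o}s, Lov\'asz, Simmons and Straus \cite{ELSS}.

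\subsection{Prior work}

\paragraph{Approximation of the $k$-distance}
Guibas, M\'erigot and Morozov \cite{GMM} gave a coarse approximation with $n$ sites. M\'erigot \cite{Mer} proved lower bounds on $\cN(\dd_{P,k},\eta)$ that are exponential in the dimension, by showing that a random halving polyhedron is nearly a ball.

\paragraph{Number of $k$-sets}
In the plane, Dey's bound $O(n^{4/3})$ \cite{Dey} was recently lowered to $O(n^{4/3-c})$ for an unspecified $c>0$ \cite{OAI}. The best published bounds in higher dimensions are $O(n^{5/2})$ for $d=3$ \cite{SST}, $O(n^{4-1/18})$ for $d=4$ \cite{Sha}, and $O(n^{d-c_d})$ with $c_d\sim d^{-5}$ in general \cite{Rub}. We know of no better bounds for points with polynomially bounded integer coordinates. T\'oth \cite{Toth} constructed sets with $n^{d-1}e^{\Omega(\sqrt{\log n})}$ halving hyperplanes.

\paragraph{Special point sets}
Sets whose largest and smallest distances have ratio $O(n^{1/d})$ have $O(n^{d-2/d})$ halving hyperplanes when $d\geq3$ \cite{EVW}; see \cite{KT} for lower bounds. This assumption is not comparable with ours. For independent samples of a distribution, the expected number of halving hyperplanes is $O(n^{d-1/2})$ in general \cite{LR}, and $O(n^{d-1})$ under spherical symmetry \cite{BS}.

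\subsection{Contributions}

A $k$-set has \emph{margin} $\eta$ if it is separated from the other points by a hyperplane at distance at least $\eta$ from all of $P$.

\begin{theoremA}
Fix $d\geq2$ and $C,\eps>0$. For any set of $n$ points in the unit ball of $\R^d$ and any $1\leq k\leq n/2$, the number of $k$-sets with margin $n^{-C}$ is
$O\big(n^{\lfloor d/2\rfloor+\eps}\,k^{\lceil d/2\rceil-1}\big)$.
\end{theoremA}

The bound is optimal up to the factor $n^\eps$, and it is at most $O(n^{d-1+\eps})$. It applies to \emph{all} the $k$-sets of a set of integer points of polynomial size, and of a slight random perturbation of any point set (Corollary~\ref{cor}). Section~\ref{sec:dtm} applies it to the $k$-distance.

The proof is by contradiction and gives no explicit constants. If the true exponent $r$ exceeded $d-1$, an extremal dual arrangement would contain a tree of nested simplices, of depth $N$ and branching about $K^r$, whose leaves are all crossed by about $K^N$ hyperplanes. We show that about $K^{(r-d+2)N}$ hyperplanes are needed. For pairwise disjoint hyperplanes this follows from a count of local minima and induction on $d$. The general case is an entropy argument. Comparing two slopes at two locations shows that the height of a random hyperplane has a law that is almost invariant under a small translation. Many of its binary digits are then uniform, and there are more of them than the entropy allows.

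Several ingredients have precedents. The count of local minima extends Lov\'asz's lemma \cite{Lov} in the forms given by Clarkson \cite{Cla} and Welzl \cite{Wel}, and uses a sampling identity as in \cite{GW}. The entropy argument is inspired by Hochman's inverse theorem \cite{Hoc}, by the projection theorems of Orponen \cite{Orp} and Wu \cite{Wu}, and by the commutator argument of Einsiedler and Katok \cite{EK}. We use none of these as a black box. The passage from $n$ to $k$ is the reduction of \cite{AACS}.

\section{Minimal vertices of arrangements}

\paragraph{Background: sweeps}
Let $\cH$ be a set of at most $M$ affine functions on $\R^d$, identified with their oriented zero hyperplanes. We always assume that the hyperplanes through any point have independent normals. The \emph{depth} of a point is
\[
f(x)=\#\{Y\in\cH;\ Y(x)<0\}.
\]
The orientations are arbitrary, because we will restrict $\cH$ to hyperplanes. A hyperplane \emph{crosses} a set if the set has points strictly on both sides of it.

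A \emph{sweep} of a convex polytope $\Omega$ is a total order on $\Omega$ that is monotone along every segment. Lexicographic orders are sweeps, and so are reversals and restrictions of sweeps. The points that come after a given point form a convex set. Hence a polytope has a unique first point, which is its only vertex from which all edges ascend.

A vertex of the arrangement in the interior of $\Omega$ is \emph{minimal} if it is the first point of the part of $\Omega$ where its $d$ functions are non-negative. Let $h_i$ be the number of minimal vertices of depth $i$.

\begin{lemma}\label{lem:sweep}
If $\Omega$ has $\phi$ faces, changing the sweep changes each $h_i$ by $O(\phi M^{d-1})$.
\end{lemma}

\begin{proof}
Shrink and translate $\Omega$ slightly, so that it is generic. A \emph{corner of order $e$} is a point $x$ in the relative interior of an $e$-dimensional face of $\Omega$ that lies on $e$ hyperplanes and is the first point of the part of $\Omega$ where these $e$ functions are non-negative. Let $g_e(u)=\sum u^{f(x)}$, summed over these corners. Then $g_d(u)=\sum h_iu^i$ and $g_e(1)\leq\phi M^e$.

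Put each function in a random set $S$ with probability $1-u$. A corner $x$ is the first point of $\Omega\cap\bigcap_{Y\in S}\{Y\geq0\}$ exactly when $S$ contains the $e$ functions vanishing at $x$ and none of those negative at $x$. Therefore
\begin{equation}\label{eq:euler}
\sum_{e=0}^d(1-u)^eg_e(u)
\end{equation}
is the probability that this polytope is non-empty, which does not depend on the sweep. Divide by $(1-u)^d$. For $e<d$, the coefficients of $g_e(u)/(1-u)^{d-e}$ of degree at most $M$ are $O(\phi M^{d-1})$.
\end{proof}

\subsection{Minimal vertices in a section}

A finite family of hyperplanes is \emph{laminar} in $\Omega$ if, in suitable coordinates, they are the graphs of affine functions $X_1<\dots<X_m$ over the projection of $\Omega$. Fill the gaps with the graphs of $(1-\theta)X_i+\theta X_{i+1}$ and with translates of $X_1$ and $X_m$. Order the points of $\Omega$ by the graph that contains them, and then lexicographically. This is a sweep, which we call \emph{adapted} to the family.

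Given a sweep, an integer $j$ and $w\geq1$, let $\cV_w(\Omega)$ be the set of vertices with $|f-j|\leq2w+2$ that are minimal for the sweep or for its reversal.

\begin{lemma}\label{lem:flux}
Let $d\geq2$, let $X$ be a generic member of a laminar family, and use an adapted sweep. Let $R\subseteq\cH$, and let $\Gamma$ be a closed cell of the arrangement of $R$ contained in the interior of $\Omega$. Then the arrangement induced in $X\cap\Gamma$ has
\[
O\Big(|\cV_w(\Omega)|/w+\big|\cV_w(\Omega)\cap\textstyle\bigcup R\big|+|R|^{d+1}wM^{d-2}\Big)
\]
minimal vertices with $|f-j|\leq w$.
\end{lemma}

\begin{proof}
Let $\Gamma^+$ be the part of $\Gamma$ on or after $X$. We apply \eqref{eq:euler} to $\Gamma^+$ and $\cH\setminus R$, both for the sweep and for its reversal; primes refer to the reversal. Depths are shifted to agree with $f$ inside $\Gamma$, and then differ from $f$ by at most one on its facets.

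The corners of order $d-1$ on $X$ are the minimal vertices of the section for the sweep, and there are none for the reversal. Let $h^X$ be their generating function. Any other facet $F$ of $\Gamma^+$ lies in some $Y\in R$. Split the vertices that are minimal within $F$ according to whether their edge into $\Gamma$ ascends or descends, with generating functions $a_F$ and $b_F$. The corners on $F$ are counted by $a_F$. Dividing \eqref{eq:euler} by $(1-u)^{d-1}$ gives
\[
h^X=(1-u)(g_d'-g_d)+\sum_F(a_F'-a_F),
\]
up to an error $O(|R|^{d}M^{d-2})$ in each coefficient.

If $Y>0$ inside $\Gamma$, the vertices counted by $a_F'$ are minimal in $\cH$ for the reversal. If $Y<0$ inside $\Gamma$, those counted by $b_F$ are minimal in $\cH$. In that case, Lemma~\ref{lem:sweep} applied in $F$ gives $a_F'-a_F=b_F-b_F'$, up to a similar error. So in both cases $a_F'-a_F$ is bounded, up to this error, by a count of vertices on $Y$ that are minimal for one of the two sweeps.

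Now sum the coefficients against a $1/w$-Lipschitz function that equals $1$ on $[j-w,j+w]$ and vanishes outside $[j-2w,j+2w]$. Summation by parts turns the factor $1-u$ into a factor $1/w$.
\end{proof}

\section{Counting $k$-sets with a margin}

\begin{theorem}\label{th:main}
Fix $d\geq2$ and $C,\eps>0$. For any set of $n$ points in the unit ball of $\R^d$ and any $1\leq k\leq n/2$, the number of $k$-sets with margin $n^{-C}$ is
$O\big(n^{\lfloor d/2\rfloor+\eps}\,k^{\lceil d/2\rceil-1}\big)$.
\end{theorem}

We prove this in Section~\ref{sec:proof}, after giving its consequences.

\begin{corollary}\label{cor}
The same bound holds for:
\begin{itemize}
\item[(i)] the number of all $k$-sets of $n$ integer points in $[-n^C,n^C]^d$;
\item[(ii)] the expected number of $k$-sets of any $n$ points of the unit ball, perturbed by independent isotropic Gaussians with standard deviation in $[n^{-C},1]$.
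\end{itemize}
In case (i), a set in general position has $O(n^{d-1+\eps})$ halving hyperplanes.
\end{corollary}

\begin{proof}
For each $k$-set, the system $a\cdot p+b\geq1$ on the $k$-set and $a\cdot p+b\leq-1$ on its complement is feasible. In case (i), Cramer's rule gives a solution of size $n^{O(1)}$, hence a margin $n^{-O(1)}$. In case (ii), with probability $1-O(n^{-d})$ all points have norm at most $n$ and all simplices have volume $n^{-O(1)}$ or more, so the same argument applies. There are never more than $O(n^d)$ $k$-sets. Finally, a halving hyperplane is dual to the lowest vertex of a cell, and this cell represents a $k$-set with $|k-n/2|\leq d$.
\end{proof}

The bound is nearly attained by the points $(i,i^2,\dots,i^d)$, $1\leq i\leq n$. Any subset that splits the indices into $d+1$ alternating runs is cut off by a hyperplane. For $k\geq d$, this gives $\Omega(n^{\lfloor d/2\rfloor}k^{\lceil d/2\rceil-1})$ $k$-sets.

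\section{Application: complexity of the $k$-distance}\label{sec:dtm}

The next result makes no assumption on the coordinates of the points.

\begin{theorem}
Fix $d\geq1$ and $C,\eps>0$, and let $d<k\leq n/2$. Every set $P$ of $n$ points in the unit ball of $\R^d$ satisfies
\[
\cN(\dd_{P,k},n^{-C})=O\big(n^{\lceil d/2\rceil+\eps}k^{\lfloor d/2\rfloor}\big).
\]
If $C$ is large enough in terms of $d$, some such sets satisfy $\cN(\dd_{P,k},n^{-C})=\Omega(n^{\lceil d/2\rceil}k^{\lfloor d/2\rfloor})$.
\end{theorem}

\begin{proof}
Move the points by at most $n^{-C}$ to distinct points of a grid of mesh $n^{-O(1)}$. This changes $\dd_{P,k}$ by at most $n^{-C}$. The new $k$-distance has one site for each order-$k$ Voronoi cell. Corollary~\ref{cor}(i), applied to the rescaled and lifted points in $\R^{d+1}$, bounds the number of these cells.

For the lower bound, take the points $p(i)=(i,\dots,i^d)$, scaled into the unit ball. Consider the sphere through the points of this curve at $d+1$ half-integer parameters in $[1,n]$. By Descartes' rule of signs, the curve crosses it at exactly these positive parameters. So every $k$-subset $S$ that splits the indices into $d+2$ alternating runs, the last one outside $S$, is cut off by a ball. There are $\Omega(n^{\lceil d/2\rceil}k^{\lfloor d/2\rfloor})$ such subsets.

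All the data are rational of polynomial height. Hence, for some $c=c(d)$, the Voronoi cell of $S$ contains a ball of radius $n^{-c}$ whose center $x_S$ has norm at most $n^c$. Different cells have different centroids $\bar p_S$, which are therefore $n^{-c}$ apart. Suppose that $\varphi_Q^w$ is within $n^{-C}$ of $\dd_{P,k}$, and let $q$ be the site that realizes $\varphi_Q^w(x_S)$. On the ball, $\nr{x-q}^2+w_q-\dd_{P,k}(x)^2$ is affine with gradient $2(\bar p_S-q)$. It is at least $-O(n^{c-C})$ there, and at most $O(n^{c-C})$ at $x_S$. Thus $\nr{q-\bar p_S}=O(n^{2c-C})$, and for large $C$ different subsets need different sites.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Logarithms and entropies are in base $2$. We use four standard facts about a set of at most $M$ hyperplanes.
\begin{itemize}
\item \emph{Cuttings} \cite{CF}. A simplex can be subdivided into $O(t^d)$ simplices, each crossed by at most $M/t$ hyperplanes.
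\item \emph{Shallow cuttings} \cite{Mat}. The points with at most $k$ hyperplanes above them can be covered by $O((M/k)^{\lfloor d/2\rfloor})$ possibly unbounded simplices, each crossed by at most $k$ hyperplanes.
\item \emph{Zones} \cite{ESS}. The cells that meet a further hyperplane have $O(M^{d-1})$ faces in total.
\item \emph{Samples} \cite{HS}. Choose each hyperplane with probability $\min(1,cK\log K/M)$, for a suitable $c=c(d)$. With probability at least $3/4$ the sample $R$ is a \emph{$K$-sample}, in the following sense. It has size $O(K\log K)$. Every simplex or segment crossed by more than $M/K$ hyperplanes is crossed by $R$. For $u\geq1$, every one crossed by at most $uM/K$ hyperplanes is crossed by $O(u\log K)$ members of $R$.
\end{itemize}

\subsection{Reduction to a statement on cuttings}

\begin{definition}
An \emph{instance} $(\Omega,\cH,M,j)$ consists of a simplex $\Omega$, a set $\cH$ of at most $M$ oriented hyperplanes, and an integer $j$. For $1\leq t\leq M$, it is \emph{$t$-tame} if for some sweep
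\begin{equation}\label{eq:tame}
\sum_{|i-j|\leq w}h_i\leq wM^{d-1}\qquad\text{for all }w\geq M/t.
\end{equation}
A \emph{$t$-cutting} is a subdivision of $\Omega$ into at most $t^{d+1}$ simplices, each crossed by at most $M/t$ hyperplanes. A simplex is \emph{$C$-active} if it has volume at least $t^{-C}\vol\Omega$ and an interior point with $|f-j|\leq M/t$.
\end{definition}

\begin{theorem}\label{th:cut}
For $d\geq1$, $C,\eps>0$ and $t\geq t_0(d,C,\eps)$, every $t$-tame instance has a $t$-cutting with at most $t^{d-1+\eps}$ $C$-active simplices.
\end{theorem}

If \eqref{eq:tame} holds only up to a constant factor $A$, the conclusion holds up to constant factors. For $d\geq2$ this follows on replacing $(M,t)$ by $(AM,At)$.

For $d=1$ we prove both statements directly. Each vertex is minimal for one of the two sweeps. With $w=M/t$, Lemma~\ref{lem:sweep} then shows that $O(Aw)$ vertices satisfy $|f-j|\leq2w+1$. Cut $\Omega$ into intervals with $\lfloor w\rfloor$ vertices each, except the last. Only $O(A)$ of them are active.

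\begin{proof}[Proof of Theorem~\ref{th:main} from Theorem~\ref{th:cut}]
Perturb the points into general position, losing at most half of the margin. By considering $2d$ cases, we may count only the subsets that lie above a hyperplane $p_d=a\cdot p'+b$ with $\nr a_\infty\leq1$, where $p=(p',p_d)$. Let $Y_p(a,b)=b+a\cdot p'-p_d$, and let $\Omega$ be a fixed large simplex. A sweep by decreasing $b$ has no minimal vertex, so the instance is tame for all $j$ and $t$.

For a set of at most $M$ points, a $j$-set with margin $M^{-C}$ gives a cell of depth $j$ that has volume $\Omega(M^{-Cd})$ in $\Omega$. In an $M$-cutting, this cell overlaps a simplex that is $C'$-active for a suitable $C'$. Each simplex overlaps at most two cells. So there are $O(M^{d-1+\eps})$ such $j$-sets.

Now take a shallow cutting, and assign each $k$-set to a simplex that contains a dual point witnessing its margin. The $k$-sets assigned to one simplex are determined by their traces on the at most $k$ points whose hyperplanes cross it. These traces have a common size and keep their margin. If $k\geq n^\eps$, the margin is polynomial in $k$, so there are $O(k^{d-1+\eps})$ traces. Otherwise there are $O(k^d)=O(k^{d-1}n^\eps)$. Multiplying by $O((n/k)^{\lfloor d/2\rfloor})$ concludes the proof.
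\end{proof}

From now on, $d\geq2$ and Theorem~\ref{th:cut} holds in dimension $d-1$. Let $r\leq d$ be the infimum of the exponents that can replace $d-1+\eps$ in Theorem~\ref{th:cut} for all $C$. We assume that
\[
g:=r-d+1>0
\]
and derive a contradiction. In terms such as $O(\delta)$ and $O(\eps N)$, the constants depend only on $d$ and $g$.

\subsection{Extremal trees}

\begin{definition}
A \emph{tree} with parameters $(K,C)$, depth $N$ and \emph{defect} $\eps$ is a $K^N$-tame instance together with a rooted tree of simplices. The root is $\Omega$, all leaves are at level $N$, and with $M_a=M/K^a$ the following hold.
\begin{itemize}
\item[(T1)] A node at level $a$ is crossed by at most $M_a$ hyperplanes. It has at most $K^{d+1}$ children, which lie in it and have disjoint interiors.
\item[(T2)] Every leaf has volume at least $K^{-CN}\vol\Omega$ and an interior point with $|f-j|\leq M_N$.
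\item[(T3)] There are at least $K^{(r-\eps)N}$ leaves.
\item[(T4)] All but $\eps N$ levels are \emph{regular}. This means that each node $B$ at such a level $a$ has at most $K^{r+\eps}$ children, all of them deep. A child is \emph{deep} if every segment from its interior to $\partial B$ is crossed by more than $M_{a+1}$ hyperplanes.
\end{itemize}
\end{definition}

When we delete leaves, we also delete the nodes left without leaves. We record two facts.

First, a node at level $a$ has at most $K^{r(b-a)+O(\eps N)}$ descendants at level $b$. Suppose that $\eps$ is small compared with $\delta$ and that $a\geq\delta N$. Then the leaves below any $K^{(r-g/3)a}$ nodes of level $a$ form an exponentially small fraction of all leaves. We call such a set of nodes \emph{negligible}.

Second, a node $B$ at level $a$ defines an instance, with the hyperplanes that cross $B$, the bound $M_a$, and a shifted $j$. Different nodes of a level have different minimal vertices. Applying \eqref{eq:tame} at the root for dyadic values of $w$ shows that, for $2\leq t\leq K^{N-a}$,
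\begin{equation}\label{eq:nontame}
O(K^{(d-1)a}\log t)\ \text{ nodes of level $a$ are not $t$-tame.}
\end{equation}

\begin{lemma}\label{lem:trees}
For every $\eps>0$ there are $K\geq1/\eps$ and $C$ for which trees of defect $\eps$ exist with arbitrarily large depth.
\end{lemma}

\begin{proof}
It suffices to obtain defect $O(\eps)$. Choose $C$ such that, for arbitrarily large $t$, some $t$-tame instance has at least $t^{r-\eps}$ $C$-active simplices in each of its $t$-cuttings. Let $C'=2C/\eps$, and let $K$ be large.

We first subdivide a $K$-tame instance on a simplex $B$, with bound $M_a$. Take a $K$-sample $R$. Call a cell of its arrangement in $B$ \emph{shallow} if one of its interior points is joined to $\partial B$ by a segment crossed by at most $M_a/K$ hyperplanes. Each vertex of a shallow cell is separated from a point of $\partial B$ by $O(\log K)$ members of $R$. Keep each member of $R$ with probability $1/\log K$, as in \cite{CS}. An interior vertex of a shallow cell then becomes a vertex in the zone of a facet of $B$ with probability $\Omega(\log^{-d}K)$. Hence the shallow cells have $O(K^{d-1}\log^dK)$ vertices, and we triangulate them with at most $K^{d-1+\eps}$ simplices.

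Next let $K_0=K^{1-\eps}$, and take a $K_0$-cutting with at most $K_0^{r+\eps}$ simplices that are $2C'$-active. Each of its simplices is crossed by $O(K^\eps\log K)$ members of $R$. Triangulate their arrangement inside it, and keep the pieces that lie in non-shallow cells. Together with the shallow simplices, these pieces form a $K$-cutting with at most $K^{d+1-\eps/2}$ simplices. The non-shallow ones are deep, and at most $K^{r+O(\eps)}$ of them are $C'$-active.

Start from an extremal instance and subdivide recursively $N=\lfloor\log_Kt\rfloor$ times, using an ordinary cutting at nodes that are not $K$-tame. One more round of ordinary cuttings gives a $t$-cutting. So at least $K^{(r-2\eps)N}$ leaves satisfy (T2), with $2C$ in place of $C$. We keep only those.

Call a step of a path \emph{thin} if the volume drops by a factor greater than $K^{C'}$. Otherwise call it \emph{wild} if the parent is not $K$-tame, \emph{shallow} if the child lies in a shallow cell, and \emph{normal} in the remaining case. Every path has at most $\eps N$ thin steps. At the cost of a factor $4^N\leq K^{\eps N}$, we may assume that all paths have the same sequence of types. If the last wild step is at level $a$, then by \eqref{eq:nontame} there are at most $K^{rN-ga+O(\eps N)}$ leaves. Hence $a=O(\eps N)$. If there are $m$ shallow steps, there are then at most $K^{rN-gm+O(\eps N)}$ leaves, so $m=O(\eps N)$. The normal levels are regular.
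\end{proof}

We normalize the root to be a regular simplex of unit volume centered at the origin. A hyperplane \emph{cuts} a leaf if their intersection has $(d-1)$-volume at least $K^{-CN}$.

Every leaf contains a ball of radius $\varrho=K^{-O(CN)}$. Suppose that $X$ crosses a leaf. The leaf contains a ball of radius $\varrho/2$ centered at distance at least $\varrho/2$ from $X$. By convexity, it contains a ball of radius $\Omega(\varrho^2)$ centered on one of the two translates of $X$ at distance $\varrho/4$. Thus, \emph{after doubling a family of hyperplanes and increasing $C$, we may replace ``crosses'' by ``cuts'', and we may round the coefficients to a grid of mesh $K^{-O(CN)}$.}

\subsection{Laminar families}

\begin{proposition}\label{prop:lam}
For every $\iota<1+g$ there is $\eps>0$ with the following property. If $K\geq1/\eps$ and $N\geq N_0(K,C)$, the leaves of a tree of defect $\eps$ cannot all be cut by a laminar family of $K^{\iota N}$ hyperplanes.
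\end{proposition}

\begin{proof}
Let $\delta$ be small compared with $1+g-\iota$, and $\eps$ small compared with $\delta$. Perturb the family to make it generic, and use an adapted sweep. Choose regular levels $a_0<\dots<a_m$ with $\delta N\leq a_0\leq2\delta N$, with $3\leq N-a_m\leq\delta N$, and with gaps between $g\delta N/8$ and $g\delta N/4$.

By tameness and Lemma~\ref{lem:sweep}, $|\cV_w(\Omega)|=O(wM^{d-1})$ for $w\geq M_N$. So at each level $a=a_i$, all but $O(K^{(r-g/2)a}N\log K)$ nodes $B$ satisfy
\begin{equation}\label{eq:few}
|\cV_w(B)|\leq wM_a^{d-1}K^{-ga/2}\qquad\text{for all }w\geq M_N.
\end{equation}
The other nodes are negligible, and we delete them.

Fix a remaining node $B$ at level $a=a_i$ and a member $X$ of the family. Let $b=a_{i+1}$ and $t=K^{b-a+2}$, so that $K^{-ga/2}\leq K^4t^{-2}$. By Markov's inequality, $B$ has a $K$-sample $R$ such that, for all dyadic $w$ between $M_a/t$ and $2M_a$, a fraction $O_K(\log t/M_a)$ of $\cV_w(B)$ lies on $\bigcup R$. Let $\Gamma$ be a cell of $R$ contained in the interior of $B$. By Lemma~\ref{lem:flux} and \eqref{eq:few}, for every $w\geq M_a/t$ the section $X\cap\Gamma$ has $O_K(wM_a^{d-2})$ minimal vertices with $|f-j|\leq w$.

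Triangulate all these sections. We obtain $O_K(1)$ instances of dimension $d-1$ that are $t$-tame up to a constant factor. By induction, they can be subdivided into $O_K(t^d)$ simplices, each crossed by at most $M_{b+2}$ hyperplanes, of which $O_K(t^{d-2+\delta})$ are $C''$-active. Here $C''$ is a large multiple of $C/\delta$.

Consider a leaf below $B$ that is cut by $X$. It lies in a deep child of $B$, so the cells of $R$ that meet its interior lie in the interior of $B$. One of our small simplices therefore overlaps the section of the leaf in volume at least $K^{-CN}/O_K(t^d)$. This simplex is active, since $|f-j|\leq2M_N\leq M_{b+2}$ inside the leaf. It meets the interior of the ancestor of the leaf at level $b+1$, which is deep, and it is crossed by fewer than $M_{b+1}$ hyperplanes. So it is contained in the ancestor at level $b$.

Hence $O_K(t^{d-2+\delta})$ nodes of level $b$ below $B$ contain a leaf cut by $X$. Multiplying over $i$, we see that $X$ cuts at most $K^{(d-2+O(\delta))N}$ remaining leaves. Since $\iota+d-2<r$, this contradicts (T3).
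\end{proof}

\subsection{General families}

For $0\leq e\leq d-1$, call a number $\iota$ \emph{$e$-safe} if the following holds for some $\eps>0$, all $K\geq1/\eps$, all $C$ and all $N\geq N_0(K,C)$: the leaves of a tree of defect $\eps$ cannot all be crossed by $K^{\iota N}$ hyperplanes parallel to a common subspace of dimension $e$. Negative numbers are safe. Let $\iota_e$ be the supremum of the $e$-safe numbers.

\begin{proposition}\label{prop:main}
We have $\iota_e\geq1+g$ for every $e$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:cut} from Proposition~\ref{prop:main}]
Truncate a tree given by Lemma~\ref{lem:trees} at a regular level $a\geq(1-2\eps)N$. The truncated tree has defect $O(\eps)$. Each of its leaves had a deep child, so it is crossed by more than $M/K^{a+1}$ members of $\cH$. A random sample of $O(K^{a+1}N\log K)$ members therefore crosses all of these leaves. Hence $\iota_0\leq1$, a contradiction.
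\end{proof}

The source of entropy in the proof of Proposition~\ref{prop:main} is the next lemma.

\begin{lemma}\label{lem:inv}
For every $\delta>0$ there is $h\geq1$, and for every $h'$ there is $\eta_1>0$, such that the following holds. Let $\lambda$ be an integer and let $2^{-h'}\leq2^\lambda|\tau|\leq2^{-h}$. Suppose that a real random variable $U$ has two copies $U_1,U_2$ with $|U_2-U_1-\tau|\leq\eta_1|\tau|$ with probability at least $1-\eta_1$. Then
\[
H\big(\lfloor2^{\lambda+1}U\rfloor\ \big|\ \lfloor2^\lambda U\rfloor\big)\geq1-\delta.
\]
\end{lemma}

\begin{proof}
We may assume $\lambda=-1$ and $\tau>0$. Let $m=\lfloor1/\tau\rfloor$, and chain the coupling to obtain copies $U_0,\dots,U_m$. If $m\eta_1\leq1$, then with probability at least $1-m\eta_1$ we have $|U_i-U_0-i\tau|\leq\tau$ for all $i$. In that case only $O(1)$ of the $U_i$ are within $3\tau$ of an integer. So $U$ is that close to an integer with probability $O(\tau+m\eta_1)$. Outside these events, $\lfloor U_m\rfloor=\lfloor U_0\rfloor+1$. The law of $\lfloor U\rfloor$ is thus within $O(\tau+m\eta_1)$ of its unit translate in total variation. Its parity is then almost unbiased given $\lfloor U/2\rfloor$.
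\end{proof}

\paragraph{Proof of Proposition~\ref{prop:main}}
Parallel hyperplanes are laminar, so Proposition~\ref{prop:lam} gives the case $e=d-1$. Suppose that $\iota_{e+1}\geq1+g$ but $\iota:=\iota_e=1+g-\mu$ with $\mu>0$. Put $m=r-\iota=d-2+\mu$.

Let $\delta$ be small compared with $\mu^2$. Let $\eps_1\leq\delta$ witness that $\iota-\delta$ is $e$-safe and that $1+g-\delta$ is $(e+1)$-safe. Let $\eps$ be small compared with $\delta\eps_1$, and with $\delta$ times the constant of Proposition~\ref{prop:lam} for the exponent $1+g-\mu/2$.

The number $\iota+\delta$ is not $e$-safe. So there are $K\geq1/\eps$, $C$, and arbitrarily deep trees of defect $\eps$ whose leaves are crossed by $K^{(\iota+\delta)N}$ hyperplanes parallel to an $e$-dimensional subspace $E$. Put $\nu=N\log K$. The symbols $O(1)$ and $o(\nu)$ refer to $N\to\infty$ with all other parameters fixed.

Use orthonormal coordinates $(x,y,z)$ with $z\in E$, $y\in\R$ and $x\in\R^q$, where $q=d-e-1$. A hyperplane is \emph{vertical} if its equation involves only $x$. After doubling and rounding the family, assign to each leaf a hyperplane $X$ that cuts it and is the graph $y=X(x)$ of an affine function. Its gradient $s$ is called its \emph{slope}. The coefficients of these functions are bounded by $2^{O(C\nu)}$, and distinct functions differ by at least $2^{-O(C\nu)}$ in some coefficient. For a node $B$ and $\xi\in\R^q$, let $\nr\xi_B$ be the length of the range of $\xi\cdot x$ on $B$.

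\paragraph{Step 1: pruning}
Group the levels into blocks of $L$ levels, where $L$ is a large constant. Put $\kappa=L\log K$ and $\chi=1+g-4\delta$. The \emph{successors} of a node at the start of a block are its descendants at the end of the block. A block is \emph{good} if each node $B$ at its start has the following properties, where $\rho>0$ does not depend on $N$.
\begin{itemize}
\item[(a)] A hyperplane parallel to $E$ crosses at most $2^{(m+2\delta)\kappa}$ successors.
\item[(b)] A vertical hyperplane crosses at most $2^{(d-2+2\delta)\kappa}$ successors.
\item[(c)] Every successor $B'$ satisfies $\rho\nr\xi_B\leq\nr\xi_{B'}\leq2^{-\chi\kappa}\nr\xi_B$ for all $\xi$.
\end{itemize}
We claim that we can keep $2^{(r-2\eps)\nu}$ leaves so that all but a fraction $O(\delta)$ of the blocks are good, and every node at a level $a\geq\delta N$ is $K^{N-a}$-tame.

The nodes that violate the last condition are negligible by \eqref{eq:nontame}, so we delete them. All but a fraction $O(\delta)$ of the blocks start after level $\delta N$ and contain at most $\eps_1L/(d+2)$ irregular levels. Let $B$ be a node at the start of such a block. It has at most $2^{(r+\eps_1)\kappa}$ successors. Call a successor \emph{thin} if its volume is less than $K^{-CL/\delta}\vol B$. A path has at most $\delta N/L$ thin steps, and the successors that are not thin satisfy the first inequality in (c).

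Among the successors that are not thin, repeatedly remove all those crossed by a hyperplane that violates (a) for the remaining ones. This uses at most $2^{(\iota-\delta)\kappa}$ hyperplanes. If $2^{(r-\eps_1)\kappa}$ successors were removed, they would span a tree of depth $L$ and defect $\eps_1$. For $L\geq N_0(K,C/\delta)$ this contradicts the choice of $\eps_1$. In the same way we enforce (b), using at most $2^{(1+g-\delta)\kappa}$ vertical hyperplanes.

Now take an Auerbach basis for $\nr\cdot_B$. A successor that violates the second inequality in (c) does so, up to a constant factor, for a basis vector. It is therefore crossed by one of $O(2^{\chi\kappa})$ fixed vertical hyperplanes. By (b) there are $O(2^{(r-2\delta)\kappa})$ such successors, and we remove them too.

In total, at most $3\cdot2^{(r-\eps_1)\kappa}$ successors of $B$ are removed. The number of paths that pass through $\delta N/L$ or more removed nodes is at most
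\[
2^{N/L}\,2^{(r+O(\eps))\nu}\,(3\cdot2^{-\eps_1\kappa})^{\delta N/L},
\]
which is an exponentially small fraction of all paths. Among the other paths, keep those with the most frequent pattern of thin and removed steps. This costs a factor $2^{N/L}\leq2^{\eps\nu/2}$ and proves the claim.

Number the good blocks $0,\dots,T-1$, so that $T\kappa=(1-O(\delta))\nu$. We call these indices \emph{times}. For a leaf, let $F_i$ and $F_i^+$ be its ancestors at the start and end of block $i$, and let $F_T$ be the leaf itself. Write $\nr\cdot_i=\nr\cdot_{F_i}$, and let $c_i\in\R^q$ be the $x$-coordinate of the centroid of $F_i$. By (c), $\nr\cdot_{i+1}\leq2^{-\chi\kappa}\nr\cdot_i$.

Choose the leaf uniformly from any subset of at least $2^{(r-3\eps)\nu}$ leaves. Then $H(X)\leq(\iota+\delta)\nu+1$, and so $H(F_T\mid X)\geq(m-2\delta)\nu$. The blocks that are not good contribute $O(\delta\nu)$ to this entropy. Together with (a), this gives
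\begin{equation}\label{eq:def}
d_i:=(m+2\delta)\kappa-H(F_i^+\mid F_i,X)\geq0,\qquad\sum_id_i=O(\delta\nu).
\end{equation}

\paragraph{Step 2: digits}
For a time $a$ and an integer \emph{scale} $\gamma$, let $y_a(\gamma)$ be the dyadic interval of length $2^{-\gamma}$ that contains $X(c_a)$. For each node $F_a$, fix linear coordinates in which $\nr\cdot_a$ is comparable to the maximum norm. Let $\sigma_a(\gamma)$ be the dyadic cube of side $2^{-\gamma}$, in these coordinates, that contains $s$.

There is a constant $\Lambda=\Lambda(C)$ such that, given the nodes, these variables take $O(1)$ values when $\gamma\leq-\Lambda\nu$, and $\sigma_a(\gamma)$ and $y_{a'}(\gamma)$ together determine $X$ when $\gamma\geq\Lambda\nu$. For $a\leq a'$, and given $F_{a'}$, we also have:
\begin{itemize}
\item given $\sigma_a(\gamma)$, the intervals $y_a(\gamma')$ and $y_{a'}(\gamma')$ determine each other up to $O(1)$ values, for all $\gamma'\leq\gamma$;
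\item $\sigma_a(\gamma)$ determines $\sigma_{a'}(\gamma')$ up to $O(1)$ values if $\gamma'\leq\gamma+\chi\kappa(a'-a)$.
\end{itemize}
For $\gamma\leq\gamma'$, define
\begin{align*}
G_a(\gamma,\gamma')&=H\big(y_a(\gamma')\mid F_a,\sigma_a(\gamma'),y_a(\gamma)\big),\\
A_{a,a'}(\gamma,\gamma')&=I\big(y_a(\gamma');F_{a'}\mid F_a,\sigma_a(\gamma'),y_a(\gamma)\big),\\
B_{a,a'}(\gamma,\gamma')&=I\big(y_{a'}(\gamma');\sigma_a(\gamma')\mid F_{a'},\sigma_a(\gamma),y_{a'}(\gamma)\big).
\end{align*}
By the first remark, $G_a-A_{a,a'}$ equals $H(y_{a'}(\gamma')\mid F_{a'},\sigma_a(\gamma'),y_{a'}(\gamma))$ up to $O(1)$. By the second, it follows that
\begin{align}
G_{a'}&\geq G_a-A_{a,a'}-O(1),\label{eq:G1}\\
G_{a'}&\geq G_a-A_{a,a'}+B_{a,a'}-O(1)\quad\text{if }\gamma'-\gamma\leq\chi\kappa(a'-a).\label{eq:G2}
\end{align}
For intervals $[\gamma,\gamma']$ with disjoint interiors, the chain rule gives
\begin{equation}\label{eq:chain}
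\sum G_a(\gamma,\gamma')\leq H(X),\qquad\sum A_{a,a'}(\gamma,\gamma')\leq I(X;F_{a'}\mid F_a).
\end{equation}

We now fix the remaining parameters. Let $b=\lfloor(1-\sqrt\delta)T\rfloor$ and $b_0=\lfloor(1-2\sqrt\delta)T\rfloor$. Let $J$ be a large constant and $L'$ a much larger one. Put $\Delta=\lfloor b_0/L'\rfloor$ and $a_l=l\Delta$. Let $\zeta$ be an integer of order $\nu$, and $D$ a multiple of $\zeta$, with
\[
D\asymp\frac{\Lambda\nu}{\delta L'},\qquad2\zeta L'\leq D.
\]
There is an integer $p\geq2$ of order $\Lambda/\delta$, independent of $J$ and $L'$, such that $\chi\kappa p\Delta\geq2D$. For large $L'$ we have $a_{L'+p}\leq b$.

Consider the variables $X$, $F_a$, $y_a(\gamma)$ and $\sigma_a(\gamma)$, where $a$ is one of the times $a_0,\dots,a_{L'+p},b_0,b$, and $\gamma\in\zeta\mathbb Z\cap[-2\Lambda\nu,2\Lambda\nu]$. There are $O(1)$ of them, and each tuple of them partitions the leaves. Pigeonhole the dyadic sizes of the classes that contain a leaf. Then repeatedly delete the classes that retain less than a suitable fraction $\nu^{-O(1)}$ of their original size. A fraction $\nu^{-O(1)}$ of the leaves remains, and \emph{from now on the leaf is uniform among these}. For any two tuples $Z,Z'$ of our variables, all non-zero conditional probabilities satisfy
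\begin{equation}\label{eq:unif}
\mathbb P(Z=z\mid Z'=z')=2^{-H(Z\mid Z')+o(\nu)}.
\end{equation}

\paragraph{Step 3: the height does not determine the slope}
We claim that there are $\eta>0$, independent of $J$, $L'$ and $\zeta$, and a scale $\gamma_*$ such that
\begin{equation}\label{eq:pure}
H\big(\sigma_{b_0}(\gamma_*)\mid\Pi\big)\geq\eta\nu,\qquad\text{where }\Pi=(F_b,y_b(\gamma_*)).
\end{equation}
Let $\omega\in[\delta\nu/2,\delta\nu]$ be a multiple of $\zeta$, so that $\nr\cdot_b\leq2^{-2\omega}\nr\cdot_{b_0}$. Suppose that \eqref{eq:pure} fails at all $O(\Lambda/\delta)$ scales of a progression of step $\omega$ that spans $[-\Lambda\nu,\Lambda\nu]$.

For each such $\gamma$ and each value of $(F_b,y_b(\gamma))$, choose at random one of the at most $2^{\eta\nu+o(\nu)}$ possible cubes $\sigma_{b_0}(\gamma)$. Keep the leaves that agree with all these choices. Also fix the interval $y_b$ at the coarsest scale, and the parity of its index at each scale. If $\eta$ is a small multiple of $\eps\delta/\Lambda$, some outcome keeps $2^{(r-4\eps)\nu}$ leaves.

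Take two distinct hyperplanes $X,X'$ of kept leaves below the same node $F_b$. Let $\gamma$ be the last scale at which their intervals $y_b$ agree. It is not the finest one, since they are distinct. Then
\[
\nr{s-s'}_b=O(2^{-\gamma-2\omega}),\qquad|X(c_b)-X'(c_b)|\geq2^{-\gamma-\omega}.
\]
So the hyperplanes kept below each node $F_b$ are laminar in it.

Let $N'\asymp\sqrt\delta N$ be the height of $F_b$ above the leaves, and put $\nu'=N'\log K$. By \eqref{eq:def},
\[
H(X\mid F_b)=H(F_T\mid F_b)-H(F_T\mid F_b,X)\leq(r-m)\nu'+O(\delta\nu).
\]
By \eqref{eq:unif}, each of the laminar families therefore has at most $2^{(1+g-\mu/2)\nu'}$ members. Some node $F_b$ has $2^{r\nu'-O(\eps\nu)}$ kept leaves, and these span a tree of defect $O(\eps/\sqrt\delta)$. This contradicts Proposition~\ref{prop:lam}.

\paragraph{Step 4: choice of the scales}
For $0\leq l\leq L'$, let $e_l(\gamma)=H(\sigma_{a_l}(\gamma)\mid\Pi)$. This function of $\gamma$ is non-decreasing and $q$-Lipschitz. Moreover $e_{l+1}\leq e_l+O(1)$, $e_l(-\Lambda\nu)=O(1)$, and $e_l(\gamma_*)\geq\eta\nu-O(1)$. Take $L'$ so large that $8qDJ\leq\eta\nu$.

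For each $v\in\{1,\dots,J\}$, define a \emph{track} $(\gamma_l)_l$ by letting $\gamma_l$ be the largest multiple of $\zeta$ with $e_l(\gamma_l)\leq5qDv+2q\zeta l$. Then
\begin{equation}\label{eq:track}
\gamma_l\leq\gamma_{l+1},\qquad\gamma_l+D\leq\gamma_*,\qquad e_{l+1}(\gamma_{l+1})-e_l(\gamma_l)\geq q\zeta.
\end{equation}
For each $l$, the scales of different tracks are at least $4D$ apart.

Given a track and $l<L'$, write $a=a_l$, $a'=a_{l+p}$, $\gamma=\gamma_l$, $F'=F_{a'}$, and
\begin{gather*}
Q=(F_a,\sigma_a(\gamma),y_a(\gamma)),\qquad S=\sigma_a(\gamma+D),\\
U=y_a(\gamma+D),\qquad U'=y_{a'}(\gamma+D),\\
\alpha_l=I(S,U;F'\mid Q),\qquad\beta_l=I(U';S\mid Q,F').
\end{gather*}
By the chain rule, the sum of $\alpha_l$ over the tracks is at most $I(X;F'\mid F_a)$. The sum of these bounds over $l$ is at most $pH(X)$.

The interval $[\gamma,\gamma+D]$ lies in an interval $[uD,(u+2)D]$ with $u$ an integer, and different tracks give different values of $u$. By the chain rule, $\beta_l\leq B_{a,a'}(uD,(u+2)D)+O(1)$. Sum \eqref{eq:G2} over $l$ and over the even values of $u$, and then over $l$ and the odd values. The terms $G$ telescope. By \eqref{eq:chain}, the sum of $\beta_l$ over all $l$ and all tracks is at most $4pH(X)+O(1)$. We can therefore fix one track with
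\begin{equation}\label{eq:small}
\sum_l(\alpha_l+\beta_l)=O(p\nu/J).
\end{equation}

\paragraph{Step 5: many digits of the height are uniform}
Fix $l<L'$ with $\gamma_{l+1}\leq\gamma_l+D/2$. This excludes $O(\delta L')$ values of $l$. We keep the notation of Step 4 and write $\alpha=\alpha_l$, $\beta=\beta_l$.

Draw a second leaf, conditionally independent of the first and with the same law given $(Q,F',U')$. Its variables carry a tilde. Let $\Sigma=(Q,S,\tilde S)$, and let $\xi$ be the center of $S$ minus the center of $\tilde S$. Put $V=\xi\cdot(c_{a'}-c_a)$ and $w_i=\nr\xi_i$. Identify $U$ and $\tilde U$ with their left endpoints. The two hyperplanes have the same interval $U'$, so
\begin{equation}\label{eq:shift}
\tilde U=U+V+O(2^{-\gamma-D}).
\end{equation}
The chain rule and data processing give
\begin{align}
I(U;F'\mid\Sigma)&\leq I(U;F'\mid Q,S)+I(U';\tilde S\mid Q,F')\leq\alpha+\beta,\label{eq:i1}\\
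I(\tilde S;F'\mid F_a,X)&\leq H(S\mid Q)-H(S\mid Q,F',U')\leq\alpha+\beta.\label{eq:i2}
\end{align}
By symmetry, \eqref{eq:i1} also holds for $\tilde U$.

Take $h$ and $\eta_1$ from Lemma~\ref{lem:inv}, with $h'=h+\chi\kappa+\log(4/\rho)$. Let $\ell$ be a constant such that $2^{-\chi\kappa\ell}$ is small compared with $\rho\eta_1$. Call a time $i$ with $a\leq i<a+\Delta$ \emph{useful} if the following three conditions hold. They depend only on $(\Sigma,F_i)$, and the probabilities in them are conditional on $(\Sigma,F_i)$.
\begin{itemize}
\item[(i)] $w_i\geq2^{-\gamma_{l+1}}$.
\item[(ii)] No interval of length $2\rho w_i/3$ contains $V$ with probability greater than $1/2$.
\item[(iii)] With probability at least $3/4$ the node $F_{i+\ell}$ is \emph{typical}, meaning that conditioning on it changes the laws of $U$ and of $\tilde U$ by at most $\eta_1/4$ in total variation.
\end{itemize}
We bound the expected number of failures of each condition.

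For (i), note that $(\Pi,\sigma_a(\gamma))$ determines $(Q,F',U')$ up to $O(1)$ values. This holds because $\gamma+D\leq\gamma_*$ and $\nr\cdot_{a'}\leq2^{-2D}\nr\cdot_a$. By \eqref{eq:track},
\[
H\big(\sigma_{a_{l+1}}(\gamma_{l+1})\mid Q,F',U'\big)\geq q\zeta-O(1).
\]
By \eqref{eq:unif}, with probability $1-o(1)$ we have $\nr{s-\tilde s}_{a_{l+1}}\geq2^{1-\gamma_{l+1}}$. Then (i) holds for all $i$.

Suppose that (i) holds and that (ii) fails for an interval with center $v_0$. Let $\mathcal A$ be the set of successors of $F_i$ crossed by one of the two vertical hyperplanes $\xi\cdot(x-c_a)=v_0\pm2\rho w_i/5$. In all other cases let $\mathcal A$ be empty. By (c), if $V$ lies in the interval then $F_i^+\in\mathcal A$. By (b), $|\mathcal A|\leq2^{1+(d-2+2\delta)\kappa}$. The set $\mathcal A$ is determined by $(F_i,X,\tilde S)$, so (a) gives
\[
H(F_i^+\mid F_i,X,\tilde S)\leq2+(m+2\delta)\kappa-\mu\kappa\,\mathbb P(F_i^+\in\mathcal A).
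\]
By \eqref{eq:i2}, the sum over $i$ of $I(F_i^+;\tilde S\mid F_i,X)$ is at most $\alpha+\beta$. The expected number of these failures is therefore at most
\[
\frac2{\mu\kappa}\Big(\alpha+\beta+\sum_{a\leq i<a+\Delta}(d_i+2)\Big).
\]

For (iii), inequality \eqref{eq:i1} gives $\sum_iI(U;F_{i+\ell}\mid\Sigma,F_i)\leq\ell(\alpha+\beta)$, and likewise for $\tilde U$. By the inequalities of Pinsker and Markov, the expected number of failures is $O(\ell\eta_1^{-2}(\alpha+\beta))$.

Now condition on a value of $(\Sigma,F_i)$ for which $i$ is useful. The node $F_{i+\ell}$ determines $V$ up to an error $w_{i+\ell}$. By (ii) and (iii), there are two typical nodes whose values of $V$ differ by some $\tau$ with $\rho w_i/4\leq|\tau|\leq w_i$. Use \eqref{eq:shift} in the first node to pass from the law of $U$ to the law of $\tilde U$, and in the second node to pass back. This couples two copies of $U$ so that
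\[
U_2-U_1=\tau+O(w_{i+\ell}+2^{-\gamma-D})
\]
with probability at least $1-\eta_1$. By (i) and the choice of $\ell$, the error is at most $\eta_1|\tau|$. Lemma~\ref{lem:inv} thus applies at every scale $\lambda$ with
\begin{equation}\label{eq:range}
2^hw_i\leq2^{-\lambda}<2^{h+\chi\kappa}w_i.
\end{equation}
There are at least $\chi\kappa-1$ such scales, and by (i) they all satisfy $\lambda<\gamma_{l+1}$.

For each $\lambda$, let $i(\lambda)$ be the first time $i\geq a$ with $2^hw_i\leq2^{-\lambda}$, or $a+\Delta$ if that is smaller. Since $w_{i}\leq2^{-\chi\kappa}w_{i-1}$, the scales in \eqref{eq:range} have $i(\lambda)=i$. Conditioning reduces entropy, so
\begin{align}
G_{a_l}(\gamma_l,\gamma_{l+1})&\geq H(y_a(\gamma_{l+1})\mid\Sigma)\notag\\
&\geq\sum_{\lambda<\gamma_{l+1}}H\big(y_a(\lambda+1)\mid y_a(\lambda),\Sigma,F_{i(\lambda)}\big)\notag\\
&\geq(1-\delta)(\chi\kappa-1)\,\mathbb E\,\#\{\text{useful times}\}.\label{eq:gain}
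\end{align}

\paragraph{Step 6: conclusion}
Sum \eqref{eq:gain} over $l$, using \eqref{eq:def} and \eqref{eq:small}. The constants $\ell$, $\eta_1$ and $p$ do not depend on $J$. So for $\kappa\geq1/\delta$ and $J$ large we obtain
\[
\sum_{l<L'}G_{a_l}(\gamma_l,\gamma_{l+1})\geq\big(1+g-O(\sqrt\delta+\delta/\mu)\big)\nu.
\]
On the other hand $G_T=0$, because the leaf determines $X$. Apply \eqref{eq:G1} to the interval $[\gamma_l,\gamma_{l+1}]$ along the times $a_l,a_{l+1},\dots,a_{L'},T$, and sum over $l$. The intervals have disjoint interiors, so \eqref{eq:chain} gives
\[
\sum_{l<L'}G_{a_l}(\gamma_l,\gamma_{l+1})\leq H(X)+O(1)\leq(1+g-\mu+\delta)\nu+O(1).
\]
Since $\delta$ is small compared with $\mu^2$, the two bounds are incompatible for large $N$. This proves Proposition~\ref{prop:main}, and with it Theorems~\ref{th:cut} and~\ref{th:main}.\qed

\section{Extension to smaller margins}

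Theorem~\ref{th:main} holds for every constant $C$. By a diagonal argument, there is a function $C(n)\to\infty$ such that the number of $k$-sets with margin $n^{-C(n)}$ is at most $n^{d-1+o(1)}$. In particular, any family of integer point sets that refutes the $k$-set conjecture must use more than $O(\log n)$ bits per coordinate. The proof gives no rate of growth for $C(n)$.

We have not been able to remove the margin. It is used in two essential ways. It confines the digits of Step 2 to $O(\nu)$ scales, and it gives the lower bound in property (c). Without it, the simplices of a tree may shrink by unbounded ratios from one level to the next, and Steps 3 to 5 no longer apply as written.

\begin{thebibliography}{99}
\bibitem{AACS} P.~K. Agarwal, B.~Aronov, T.~M. Chan and M.~Sharir, On levels in arrangements of lines, segments, planes, and triangles, \emph{Discrete Comput. Geom.} 19 (1998).
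\bibitem{BS} I.~B\'ar\'any and W.~Steiger, On the expected number of $k$-sets, \emph{Discrete Comput. Geom.} 11 (1994).
\bibitem{CCM} F.~Chazal, D.~Cohen-Steiner and Q.~M\'erigot, Geometric inference for probability measures, \emph{Found. Comput. Math.} 11 (2011).
\bibitem{CF} B.~Chazelle and J.~Friedman, A deterministic view of random sampling and its use in geometry, \emph{Combinatorica} 10 (1990).
\bibitem{Cla} K.~L. Clarkson, A bound on local minima of arrangements that generalizes the upper bound theorem, \emph{Discrete Comput. Geom.} 10 (1993).
\bibitem{CS} K.~L. Clarkson and P.~W. Shor, Applications of random sampling in computational geometry, II, \emph{Discrete Comput. Geom.} 4 (1989).
\bibitem{Dey} T.~K. Dey, Improved bounds for planar $k$-sets and related problems, \emph{Discrete Comput. Geom.} 19 (1998).
\bibitem{ESS} H.~Edelsbrunner, R.~Seidel and M.~Sharir, On the zone theorem for hyperplane arrangements, \emph{SIAM J. Comput.} 22 (1993).
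\bibitem{EVW} H.~Edelsbrunner, P.~Valtr and E.~Welzl, Cutting dense point sets in half, \emph{Discrete Comput. Geom.} 17 (1997).
\bibitem{EK} M.~Einsiedler and A.~Katok, Invariant measures on $G/\Gamma$ for split simple Lie groups, \emph{Comm. Pure Appl. Math.} 56 (2003).
\bibitem{ELSS} P.~Erd\H{o}s, L.~Lov\'asz, A.~Simmons and E.~G. Straus, Dissection graphs of planar point sets, in \emph{A Survey of Combinatorial Theory}, North-Holland, 1973.
\bibitem{GW} B.~G\"artner and E.~Welzl, A simple sampling lemma: analysis and applications in geometric optimization, \emph{Discrete Comput. Geom.} 25 (2001).
\bibitem{GMM} L.~Guibas, Q.~M\'erigot and D.~Morozov, Witnessed $k$-distance, \emph{Discrete Comput. Geom.} 49 (2013).
\bibitem{HS} S.~Har-Peled and M.~Sharir, Relative $(p,\eps)$-approximations in geometry, \emph{Discrete Comput. Geom.} 45 (2011).
\bibitem{Hoc} M.~Hochman, On self-similar sets with overlaps and inverse theorems for entropy, \emph{Ann. of Math.} 180 (2014).
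\bibitem{KT} I.~Kov\'acs and G.~T\'oth, Dense point sets with many halving lines, arXiv:1704.00229.
\bibitem{LR} B.~Leroux and L.~Rademacher, Improved bounds for the expected number of $k$-sets, arXiv:2106.04782.
\bibitem{Lov} L.~Lov\'asz, On the number of halving lines, \emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} 14 (1971).
\bibitem{Mat} J.~Matou\v{s}ek, Reporting points in halfspaces, \emph{Comput. Geom.} 2 (1992).
\bibitem{Mer} Q.~M\'erigot, Lower bounds for $k$-distance approximation, arXiv:1303.5388.
\bibitem{OAI} OpenAI, A power saving for planar halving lines, preprint, September 2026, github.com/openai/math.
\bibitem{Orp} T.~Orponen, On the projections of Ahlfors regular sets in the plane, arXiv:2410.06872.
\bibitem{Rub} N.~Rubin, Improved bounds for point selections and halving hyperplanes in higher dimensions, arXiv:2403.00412.
\bibitem{Sha} M.~Sharir, An improved bound for $k$-sets in four dimensions, \emph{Combin. Probab. Comput.} 20 (2011).
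\bibitem{SST} M.~Sharir, S.~Smorodinsky and G.~Tardos, An improved bound for $k$-sets in three dimensions, \emph{Discrete Comput. Geom.} 26 (2001).
\bibitem{Toth} G.~T\'oth, Point sets with many $k$-sets, \emph{Discrete Comput. Geom.} 26 (2001).
\bibitem{Wel} E.~Welzl, Entering and leaving $j$-facets, \emph{Discrete Comput. Geom.} 25 (2001).
\bibitem{Wu} M.~Wu, Projection theorems with countably many exceptions and applications to the exact overlaps conjecture, arXiv:2503.21923.
\end{thebibliography}

\end{document}
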